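\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\hK}{\widehat{K}_{1}}

\begin{document}

\title{Compact contractible manifolds with the same interior}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every dimension at least six, we construct infinitely many pairwise
non-homeomorphic compact contractible smooth manifolds whose interiors are
diffeomorphic. Their boundaries are $h$-cobordant homology spheres of different
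simple homotopy types. These are obtained from a plus construction performed
over two coefficient rings at once, and they are distinguished by a
Reidemeister torsion taken modulo units.
\end{abstract}

\section{Introduction}

This note concerns the question whether a compact contractible manifold can be
recovered, up to homeomorphism, from its interior. We answer it negatively in
every dimension $d\geq 6$. The examples come from a general construction of
homology spheres with very little twisted homology. The same construction gives
infinitely many homology spheres with homeomorphic suspensions. We begin with
what is known.

Let $M$ be a compact manifold of dimension at least six with connected
boundary. The compact manifolds with the same interior as $M$ are those obtained
by attaching an $h$-cobordism to $\partial M$ (cf. Siebenmann \cite{sie} and
Stallings \cite{sta}). So the interior determines $M$ when the Whitehead group
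$\Wh(\pi_1(\partial M))$ vanishes. Non-vanishing of this group does not decide
the question, because a nontrivial $h$-cobordism may have homeomorphic ends.
Hausmann and Jahren \cite{hj} survey this subject.

Milnor \cite{mi61} shows that $L(7,1)\times D^{5}$ and $L(7,2)\times D^{5}$ are
not diffeomorphic, although their interiors are. Farrell and Hsiang \cite{fh}
find $h$-cobordant closed manifolds which are not homeomorphic. Infinite
families are obtained by Jahren and Kwasik \cite{jk} in odd dimensions, and by
Nagy, Nicholson and Powell \cite{nnp} in even dimensions. The latter families are
homotopy equivalent to the product of a circle and a lens space, and are
produced from the Nil group $NK_1$ of the group ring of a finite cyclic group.

The boundary of a compact contractible manifold is a homology sphere. By
Kervaire \cite{ker}, the fundamental groups of homology $n$-spheres $(n\geq 5)$
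are the finitely presented groups $\pi$ which are superperfect, i.e.
$H_1(\pi;\Z)=H_2(\pi;\Z)=0$. In dimensions at most four, a compact contractible
manifold is determined up to homeomorphism by its interior. This rests on the
work of Perelman and Freedman (see Section 4 of Kim \cite{kim}). In most higher
dimensions, Kim \cite{kim} constructs homotopy equivalent homology spheres which
are not $h$-cobordant. The contractible manifolds that they bound have
non-homeomorphic interiors. Our question asks instead for homology spheres which
are $h$-cobordant and not homeomorphic. We know of no earlier example in any
dimension.

The usual tool for separating $h$-cobordant manifolds is the Reidemeister
torsion of an acyclic local system. An even-dimensional homology sphere has
Euler characteristic $2$, so it has no such system. We will therefore allow two
homology modules, each free of rank one over a ring $R$. The torsion is then
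defined modulo the units of $R$, and it remains effective when $R$ has few
units. The rings that we use are of the following kind.

\begin{definition}
\label{adm}Let $\pi$ be a group and $I\subset\Z[\pi]$ the augmentation ideal. A
quotient ring $R=\Z[\pi]/J$ is \emph{admissible} if
\begin{enumerate}
\item[(a)] $J$ is invariant under the involution $g\mapsto g^{-1}$, and
$I+J=\Z[\pi]$;
\item[(b)] $R$ has invariant basis number;
\item[(c)] $H_1(\pi;R)=H_2(\pi;R)=0$.
\end{enumerate}
\end{definition}

\textit{Conventions.} Manifolds that we construct are smooth, and homology
spheres are integral. We write $\hK(R)$ for the quotient of $K_1(R)$ by the
classes of the units of $R$. The image of $\xi\in\Wh(\pi)$ in $\hK(R)$ is denoted
by $\xi_R$. The conjugate transpose of a matrix $Q$ is $Q^{\ast}$, and
$\xi\mapsto\bar\xi$ is the induced involution.

The general construction is as follows.

\begin{theorem}
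\label{main}Let $\pi$ be a finitely presented superperfect group, let
$R=\Z[\pi]/J$ be admissible, and let $n\geq 5$. For each $\xi\in\Wh(\pi)$ there is
a compact contractible $(n+1)$-manifold $M_\xi$, with an identification
$\pi_1(\partial M_\xi)=\pi$, such that:
\begin{enumerate}
\item[(i)] the interiors of the $M_\xi$ are all diffeomorphic, and their
boundaries are all $h$-cobordant;
\item[(ii)] $H_q(\partial M_\xi;R)$ is isomorphic to $R$ for $q=2,\,n-2$, and is
zero otherwise;
\item[(iii)] if a simple homotopy equivalence
$\partial M_\xi\rightarrow\partial M_\eta$ induces an automorphism $\alpha$ of
$\pi$ with $\alpha(J)=J$, then
\begin{equation*}
\alpha_{\ast}\big(\xi-(-1)^{n}\bar\xi\,\big)_R=\big(\eta-(-1)^{n}\bar\eta\big)_R
\quad\text{in }\hK(R).
\end{equation*}
\end{enumerate}
\end{theorem}

We apply Theorem \ref{main} to the universal central extension of a suitable
left-orderable group. This gives the answer to the question.

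\begin{theorem}
\label{contr}For every $d\geq 6$ there are compact contractible smooth
$d$-manifolds $M_1,M_2,\ldots$ whose interiors are all diffeomorphic and whose
boundaries are pairwise not simple homotopy equivalent. In particular, no two of
the $M_i$ are homeomorphic.
\end{theorem}

Thus $d=5$ is the only dimension left open (see Remark \ref{five}). For closed
manifolds we have the following consequence.

\begin{corollary}
\label{susp}For every $n\geq 5$ there are pairwise non-homeomorphic smooth
homology $n$-spheres $\Sigma_1,\Sigma_2,\ldots$ such that
\begin{enumerate}
\item[(i)] the products $\Sigma_i\times\mathbb{R}$ are all diffeomorphic;
\item[(ii)] the suspensions of the $\Sigma_i$ are all homeomorphic, but no two of
them are PL homeomorphic.
\end{enumerate}
\end{corollary}

Section 2 collects what we need on torsion, $h$-cobordisms and Nil groups.
Section 3 contains the proof of Theorem \ref{main}. In Section 4 we construct the
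group and the ring, and deduce Theorem \ref{contr} and Corollary \ref{susp}.

\section{Preliminaries and basic facts}

\subsection{Torsion modulo units}

Let $R$ be a ring with involution and with invariant basis number. Consider a
finite based free chain complex over $R$ whose homology modules are free and
based. Milnor \cite[\S\S 3--4]{mi66} defines its torsion in $K_1(R)/\{\pm1\}$. For
a based short exact sequence $0\rightarrow D'\rightarrow D\rightarrow
D''\rightarrow 0$ of such complexes, Theorem 3.2 of \cite{mi66} states that
\begin{equation}
\tau(D)=\tau(D')+\tau(D'')+\tau(\mathcal{H}),  \label{sum}
\end{equation}
where $\mathcal{H}$ is the long exact homology sequence, viewed as an acyclic
based complex.

Call a finite based free complex $D$ \emph{thin} if each $H_q(D)$ is zero or free
of rank one. Two bases of a free module of rank one differ by a unit. Hence a
thin complex has a torsion
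\begin{equation*}
\hat\tau(D)\in\hK(R)
\end{equation*}
which does not depend on the choice of homology bases.

\begin{lemma}
\label{tors}Let $D,D',D''$ be thin complexes.
\begin{enumerate}
\item[(1)] Suppose that $0\rightarrow D'\rightarrow D\rightarrow D''\rightarrow 0$
is based exact and that each map in the homology sequence is zero or an
isomorphism. Then $\hat\tau(D)=\hat\tau(D')+\hat\tau(D'')$.
\item[(2)] If $f:D\rightarrow D'$ is a chain equivalence, then
$\hat\tau(D')=\hat\tau(D)+\tau(f)$ in $\hK(R)$.
\item[(3)] Suppose that $\hat\tau(D)=0$ and that the homology of $D$ is one copy of
$R$, in degree $q$. Then the homology of the dual complex $D^{d-\ast}$ is one
copy of $R$, in degree $d-q$, and $\hat\tau(D^{d-\ast})=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the term $\tau(\mathcal{H})$ of (\ref{sum}) is a signed sum of classes of
units. Part (2) follows by applying (1) to the algebraic mapping cylinder. For
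(3), let $R[q]$ be the complex with one copy of $R$ in degree $q$. A basis of
$H_q(D)$ gives a chain equivalence $f:R[q]\rightarrow D$, and $\tau(f)=0$ in
$\hK(R)$ by (2). Its dual $D^{d-\ast}\rightarrow R[d-q]$ is a chain equivalence
with torsion $\pm\overline{\tau(f)}=0$. Now apply (2) again.
\end{proof}

Suppose that $R$ is a quotient of $\Z[\pi]$ and that $Y$ is a finite complex with
fundamental group $\pi$. Lifts of the cells give a basis of
$C_{\ast}(Y;R)=R\otimes_{\Z[\pi]}C_{\ast}(\tilde Y)$. When this complex is thin, we
write $\hat\tau(Y)$ for its torsion. The same notation is used for pairs.
Homeomorphisms of finite complexes are simple homotopy equivalences, by
Chapman \cite{cha}.

\subsection{Homology spheres and $h$-cobordisms}

The next two lemmas are classical.

\begin{lemma}[Kervaire \cite{ker}, Theorem 3]
\label{kerv}Let $\Sigma$ be a smooth homology $n$-sphere with $n\geq5$. The
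connected sum of $\Sigma$ with a suitable homotopy sphere bounds a compact
contractible smooth manifold.
\end{lemma}

\begin{lemma}[Milnor \cite{mi66}, \S\S 10--11; Stallings \cite{sta}]
\label{hcob}Let $Y$ be a closed connected oriented smooth $n$-manifold with
$n\geq5$, and let $\xi\in\Wh(\pi_1(Y))$. There is a smooth $h$-cobordism
$(W;Y,Y')$ with $\tau(W,Y)=\xi$. It satisfies $\tau(W,Y')=(-1)^{n}\bar\xi$.
Moreover, $W-Y'$ is diffeomorphic to $Y\times[0,1)$ relative to $Y$, and the
same holds with $Y$ and $Y'$ interchanged.
\end{lemma}

\subsection{Basic facts on Nil groups}

Let $A$ be a commutative ring. The group $NK_1(A)$ is the kernel of the map
$K_1(A[u])\rightarrow K_1(A)$ given by $u\mapsto0$. Each of its elements has the
form $[1-uQ]$ for a nilpotent matrix $Q$ over $A$. For $k\geq1$ there are natural
endomorphisms
\begin{equation*}
V_k[1-uQ]=[1-u^{k}Q],\qquad F_k[1-uQ]=[1-uQ^{k}].
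\end{equation*}
They are the induction and the transfer for the substitution $u\mapsto u^k$. As
in Farrell \cite{far}, we will use the properties
\begin{equation}
F_kV_k=k,\qquad\text{and for each fixed }z,\ F_kz=0\text{ for all large }k.
\label{FV}
\end{equation}

The fundamental theorem of $K$-theory (Chapter XII of Bass \cite{bass}) gives
\begin{equation*}
K_1(A[s,s^{-1}])=K_1(A)\oplus K_0(A)\oplus NK_1(A)\oplus NK_1(A).
\end{equation*}
Here $K_0(A)$ is included by multiplication with the class of $s$. The last two
summands are included by $u\mapsto s$ and by $u\mapsto s^{-1}$. Denote by
\begin{equation*}
\nu:K_1(A[s,s^{-1}])\rightarrow NK_1(A)
\end{equation*}
the projection to the summand given by $u\mapsto s$. It kills the class of
$as^{j}$ for every unit $a\in A$ and every $j\in\Z$. The substitution
$\sigma_k:s\mapsto s^{k}$ preserves the four summands, and
\begin{equation}
\nu\circ(\sigma_k)_{\ast}=V_k\circ\nu.  \label{sig}
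\end{equation}

Our source of Whitehead torsion is the following result (see also Section 1.4 of
\cite{nnp}, and Weibel \cite{wei} for the assertion on orders).

\begin{lemma}[Martin \cite{mar}]
\label{nil}Let $C$ be a cyclic group of order $p^{3}$, where $p$ is an odd prime.
Then $NK_1(\Z[C])$ is a nonzero $p$-primary torsion group.
\end{lemma}

\section{Proof of Theorem \ref{main}}

We first construct an acyclic $3$-complex whose homology over $R$ is a single
copy of $R$. The $3$-cells are attached along spherical classes which belong to a
basis of twisted homology. This is the plus construction with coefficients of
Higson, Roe and Schick \cite{hrs} and of Ye \cite{ye1,ye2}, which we carry out
over the product ring $\Z\times R$. It depends on Hopf's exact sequence in the
following form.

\begin{lemma}[Higson--Roe--Schick \cite{hrs}, Lemma 2.2]
\label{hopf}For a connected CW complex $X$ with fundamental group $\pi$ and a
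right $\Z[\pi]$-module $S$, the sequence
\begin{equation*}
S\otimes_{\Z[\pi]}\pi_2(X)\rightarrow H_2(X;S)\rightarrow H_2(\pi;S)\rightarrow0
\end{equation*}
is exact.
\end{lemma}

\begin{lemma}
\label{complex}Let $\pi$ and $R$ be as in Theorem \ref{main}. There is a finite
complex $K$ of dimension at most $3$ with $\pi_1(K)=\pi$ such that $K$ is acyclic
over $\Z$, the homology $H_{\ast}(K;R)$ is one copy of $R$ in degree $2$, and
$\hat\tau(K)=0$.
\end{lemma}

\begin{proof}
Let $X$ be a finite simplicial $2$-complex with fundamental group $\pi$, and put
$C_q=C_q(X;R)$. We have $H_0(X;R)=\Z[\pi]/(I+J)=0$ and $H_1(X;R)=H_1(\pi;R)=0$.
Therefore
\begin{equation*}
0\rightarrow H_2(X;R)\rightarrow C_2\rightarrow C_1\rightarrow C_0\rightarrow0
\end{equation*}
is split exact, and $H_2(X;R)\oplus C_1\cong C_2\oplus C_0$. After wedging $X$ with
finitely many $2$-spheres, we may assume that $H_2(X;R)$ is free of rank
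$\chi(X)$.

Choose a basis of $H_2(X;R)$, and represent the resulting torsion of
$C_{\ast}(X;R)$ by an invertible matrix. Wedging on another $2$-sphere and
appending its class to the basis does not change the torsion. So we may assume
that $\chi(X)$ is at least the size of this matrix. Changing the basis by the
matrix or its inverse then makes the torsion zero. Call the new basis
$e_0,e_1,\ldots,e_b$, where $b=\chi(X)-1$. Since $\pi$ is perfect, $H_2(X;\Z)$ is
free abelian of rank $b$. Let $f_1,\ldots,f_b$ be a basis.

Put $S=\Z\times R$. As $I+J=\Z[\pi]$, the map $\Z[\pi]\rightarrow S$ is onto. Thus
every element of $S\otimes_{\Z[\pi]}\pi_2(X)$ has the form $1\otimes a$. Also
$H_2(\pi;S)=H_2(\pi;\Z)\oplus H_2(\pi;R)=0$. By Lemma \ref{hopf}, the map
\begin{equation*}
\pi_2(X)\rightarrow H_2(X;\Z)\oplus H_2(X;R)
\end{equation*}
is onto. For $1\leq i\leq b$, choose $a_i\in\pi_2(X)$ with image $(f_i,e_i)$. Let
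$K$ be obtained from $X$ by attaching $3$-cells along $a_1,\ldots,a_b$.

Over $\Z$, the boundary map $H_3(K,X)\rightarrow H_2(X)$ is an isomorphism, so $K$
is acyclic. Over $R$, it takes the cells to $e_1,\ldots,e_b$. Hence $H_2(K;R)$ is
free on the image of $e_0$, and the other homology modules vanish. With these
bases, the sequence
\begin{equation*}
0\rightarrow H_3(K,X;R)\rightarrow H_2(X;R)\rightarrow H_2(K;R)\rightarrow0
\end{equation*}
has zero torsion. So do $C_{\ast}(X;R)$ and $C_{\ast}(K,X;R)$. Formula (\ref{sum})
gives $\hat\tau(K)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X\subset K$ be as in the proof of Lemma \ref{complex}. We thicken $K$ to an
$(n+1)$-manifold. Embed $X$ in $\mathbb{R}^{n+1}$ and let $N'$ be a smooth regular
neighborhood. It is parallelizable and has handles of index at most $2$. The map
$\pi_2(\partial N')\rightarrow\pi_2(N')$ is onto, and $\partial N'$ has dimension
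$n\geq5$. By general position, the classes $a_i$ are represented by disjoint
embedded $2$-spheres in $\partial N'$. Their normal bundles are stably trivial of
rank $n-2\geq3$, and are therefore trivial. Attaching $3$-handles along these
spheres gives a compact oriented manifold $N$ which is simple homotopy
equivalent to $K$.

Put $\Sigma=\partial N$. The dual handles have index at least $n-2\geq3$, so
$\Sigma$ is connected and $\pi_1(\Sigma)=\pi_1(N)=\pi$. Since $N$ is acyclic,
$\Sigma$ is a homology $n$-sphere.

Next we compute the homology and the torsion of $\Sigma$ over $R$. The homology of
$N$ is one copy of $R$ in degree $2$, and $\hat\tau(N)=0$. Poincar\'{e} duality
gives a simple chain equivalence from $C^{n+1-\ast}(N;R)$ to
$C_{\ast}(N,\Sigma;R)$ (Theorem 2.1 in Wall \cite{wall}). By Lemma \ref{tors}, the
homology of $(N,\Sigma)$ is one copy of $R$ in degree $n-1$, and
$\hat\tau(N,\Sigma)=0$. As $n-1\geq4$, the exact sequence of the pair consists of
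two isomorphisms
\begin{equation*}
H_2(\Sigma;R)\overset{\cong}{\rightarrow}H_2(N;R),\qquad
H_{n-1}(N,\Sigma;R)\overset{\cong}{\rightarrow}H_{n-2}(\Sigma;R),
\end{equation*}
and all other terms vanish. Thus $\Sigma$ has the homology stated in (ii), and
Lemma \ref{tors}(1) gives $\hat\tau(\Sigma)=0$.

Connected sum with a homotopy sphere does not change the homeomorphism type of
$\Sigma$. By Lemma \ref{kerv}, we may therefore assume that $\Sigma$ bounds a
compact contractible manifold $M$. For $\xi\in\Wh(\pi)$, let
$(W_\xi;\Sigma,\Sigma_\xi)$ be the $h$-cobordism of Lemma \ref{hcob}, and define
\begin{equation*}
M_\xi=M\cup_{\Sigma}W_\xi .
\end{equation*}
This is a compact contractible manifold with boundary $\Sigma_\xi$. We identify
$\pi_1(\Sigma_\xi)$ with $\pi$ through $W_\xi$. The interior of $M_\xi$ is
diffeomorphic to $M\cup_\Sigma(\Sigma\times[0,1))$, and hence to the interior of
$M$. This proves (i). Part (ii) holds because $\Sigma_\xi\simeq\Sigma$.

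Applying Lemma \ref{tors}(2) to the two ends of $W_\xi$, we get
\begin{equation*}
\hat\tau(\Sigma)+\xi_R=\hat\tau(W_\xi)=\hat\tau(\Sigma_\xi)+(-1)^{n}\bar\xi_R .
\end{equation*}
So $\hat\tau(\Sigma_\xi)=(\xi-(-1)^{n}\bar\xi\,)_R$. In the situation of (iii),
$\alpha$ induces an automorphism of $R$. The given map induces a simple chain
equivalence from $C_{\ast}(\Sigma_\xi;R)$, with scalars changed by $\alpha$, to
$C_{\ast}(\Sigma_\eta;R)$. Therefore
$\alpha_{\ast}\hat\tau(\Sigma_\xi)=\hat\tau(\Sigma_\eta)$, which is (iii).
\end{proof}

\begin{remark}
\label{five}For $n=4$ the two degrees in (ii) coincide. The homology would then
have rank two, and the torsion would be defined only modulo $2\times2$ matrices.
The embedding of the spheres $a_i$ and Lemma \ref{hcob} also require $n\geq5$. Our
argument says nothing about contractible $5$-manifolds.
\end{remark}

\section{Applications}

The following notation is fixed for this section. Let $C$ be a cyclic group of
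order $125$ and let $\zeta$ be a primitive sixth root of unity. Put
\begin{equation*}
A=\Z[\zeta][C],\qquad B=A[s,s^{-1}],\qquad
\mu=\langle\zeta\rangle\times C\subset A^{\times}.
\end{equation*}
The group $\mu$ is cyclic of order $750$, and it generates the ring $A$. Let
$\Mon_m\subset GL_m(B)$ be the group of monomial matrices whose nonzero entries
lie in $\mu\times\langle s\rangle$. We identify $\mu$ with a central subgroup of
$\Mon_m$, consisting of scalar matrices.

\subsection{A superperfect group with a monomial representation}

We need a group with enough torsion to have a large Whitehead group. This torsion
should be central, so that the ring $R$ has only the obvious units.

\begin{proposition}
\label{group}There exist a finitely presented superperfect group $\pi$ with
center $\cZ$, a homomorphism $\rho:\pi\rightarrow\Mon_m$ for some $m$, and an
element $t\in\pi$, such that:
\begin{enumerate}
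\item[(i)] $\cZ$ is finitely generated and $\pi/\cZ$ is left-orderable;
\item[(ii)] $\rho$ restricts to a surjection $\chi:\cZ\rightarrow\mu$, and $\chi$
maps some subgroup of $\cZ$ isomorphically onto $C$;
\item[(iii)] $\rho(t)=\diag(s^{2},s^{-1},s^{-1},1,\ldots,1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a perfect left-orderable group $G$.} Let $\Gamma$ be the preimage of
the $(2,3,7)$ triangle group in the universal cover of $PSL_2(\mathbb{R})$. It is
the fundamental group of the Brieskorn homology sphere $\Sigma(2,3,7)$ (cf. Milnor
\cite{mi75}), so it is finitely presented and superperfect. It acts faithfully on
the line by increasing homeomorphisms, so it is left-orderable.

The triangle group contains the fundamental group of the Klein quartic, of genus
$3$, with finite index. A cover of degree $125$ of this surface has genus $251$.
Let $\Gamma_0\subset\Gamma$ be the preimage of its fundamental group. Then
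$\Gamma_0$ is the fundamental group of the unit tangent bundle of a surface of
genus $251$, and
\begin{equation*}
T:=H_1(\Gamma_0;\Z)\cong\Z^{502}\oplus\Z/500 .
\end{equation*}
Write $\Gamma/\Gamma_0=\{\omega_1,\ldots,\omega_r\}$, and set
\begin{equation*}
E=\ker(\Z[\Gamma/\Gamma_0]\rightarrow\Z),\qquad G=E\rtimes\Gamma .
\end{equation*}
Shapiro's lemma and the exact coefficient sequence give $H_0(\Gamma;E)=0$ and
$H_1(\Gamma;E)\cong T$. In particular, $G$ is perfect. It is also finitely
presented and left-orderable, as both properties pass to extensions.

\emph{Step 2: torsion in $H_2(G;\Z)$.} Let $I_\Gamma$ be the augmentation ideal of
$\Z[\Gamma]$, and let $L=I_\Gamma\otimes_{\Z[\Gamma_0]}\Z$. Applying
$-\otimes_{\Z[\Gamma_0]}\Z$ to
$0\rightarrow I_\Gamma\rightarrow\Z[\Gamma]\rightarrow\Z\rightarrow0$ gives an exact
sequence of left $\Gamma$-modules
\begin{equation*}
0\rightarrow T\rightarrow L\rightarrow E\rightarrow0,
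\end{equation*}
with trivial action on $T$. The group $H_0(\Gamma;L)$ is a quotient of
$I_\Gamma/I_\Gamma^{2}=0$. Hence $\tilde G=L\rtimes\Gamma$ is a perfect central
extension of $G$ by $T$. Let $U$ be the universal central extension of $G$. The
canonical map $U\rightarrow\tilde G$ is onto, and it restricts to a surjection
\begin{equation*}
\theta:H_2(G;\Z)\rightarrow T .
\end{equation*}

Multiplication by $-1$ on $L$ and on $E$ defines compatible involutions $\iota$ of
$\tilde G$ and of $G$. By naturality, $\theta\iota_{\ast}=-\theta$. Let
$H'\subset H_2(G;\Z)$ be the image of $H_2(E;\Z)=\bigwedge^{2}E$. Then
$\iota_{\ast}$ is the identity on $H'$, so $2\theta(H')=0$. Since
$H_2(\Gamma;\Z)=0$, the Lyndon--Hochschild--Serre spectral sequence shows that
$H_2(G;\Z)/H'$ is a quotient of $H_1(\Gamma;E)\cong T$. After inverting $2$, we thus
have surjections
\begin{equation*}
T[\tfrac12]\twoheadrightarrow(H_2(G;\Z)/H')[\tfrac12]
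\overset{\theta}{\twoheadrightarrow}T[\tfrac12].
\end{equation*}
Both are isomorphisms, since $T[\frac12]$ is a Noetherian $\Z[\frac12]$-module. It
follows that $\theta$ maps the $(-1)$-eigenspace of $\iota_{\ast}$ on
$H_2(G;\Z)[\frac12]$ isomorphically onto $T[\frac12]$. Inverting $2$ does not change
$5$-primary torsion. So $H_2(G;\Z)$ has a cyclic subgroup $C'$ of order $125$ which
$\theta$ maps isomorphically onto the $5$-primary torsion subgroup of $T$. Choose a
surjection $\lambda:T\rightarrow\mu$ which maps $\theta(C')$ isomorphically onto
$C$.

\emph{Step 3: two representations of $G$.} As an abelian group, $L\cong T\oplus E$.
Hence the finite $\Gamma$-module
\begin{equation*}
L'=L/(\ker\lambda+750L)
\end{equation*}
is isomorphic to $\mu\oplus E/750E$ as an abelian group. Let $\Gamma'$ be the image
of $\Gamma$ in $\mathrm{Aut}(L')$. The finite group $\Phi=L'\rtimes\Gamma'$ contains
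$\mu$ as a central subgroup. The module $\Z[\Phi]\otimes_{\Z[\mu]}A$ is free over
$A$ of rank $m=[\Phi:\mu]$, and $m\geq750^{r-1}\geq r$. In a basis of coset
representatives, $\Phi$ acts by monomial matrices with nonzero entries in $\mu$, and
$\mu$ acts by scalars. The composite
$\tilde G\rightarrow\Phi\rightarrow\Mon_m$ restricts to $\lambda$ on $T$. It
therefore induces a homomorphism
\begin{equation*}
\rho_1:G\rightarrow\Mon_m/\mu .
\end{equation*}

We define $\rho_2:G\rightarrow\Mon_m/\mu$ as follows. The group $\Gamma$ permutes the
first $r$ basis vectors as it permutes the cosets $\omega_i$, and fixes the others.
An element $\sum c_i\omega_i\in E$ acts by
$\diag(s^{c_1},\ldots,s^{c_r},1,\ldots,1)$.

\emph{Step 4: the group $\pi$.} The free product $G\ast G$ is finitely presented and
perfect, and its center is trivial. It is left-orderable, because the kernel of
$G\ast G\rightarrow G\times G$ is free. Let $\pi$ be its universal central
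extension. Then $\pi$ is superperfect, and its center is
$\cZ=H_2(G\ast G;\Z)$. This group is finitely generated, so $\pi$ is finitely
presented. This proves (i).

By universality, $\rho_1\ast\rho_2$ lifts to a homomorphism
$\rho:\pi\rightarrow\Mon_m$, which maps $\cZ$ into $\mu$. The inclusion of the first
free factor lifts to $U\rightarrow\pi$. The two composites
$U\rightarrow\pi\rightarrow\Mon_m$ and $U\rightarrow\tilde G\rightarrow\Mon_m$ agree
modulo the central subgroup $\mu$. They are equal, since $U$ is perfect. Hence the
composite $H_2(G;\Z)\rightarrow\cZ\rightarrow\mu$ is $\lambda\theta$. This map is
onto, and it takes $C'$ isomorphically onto $C$. So (ii) holds.

Finally, lift the element $2\omega_1-\omega_2-\omega_3\in E$ of the second free
factor to $t\in\pi$. Then (iii) holds up to a scalar in $\mu$. As $\chi$ is onto, we
can remove this scalar by multiplying $t$ by a central element.
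\end{proof}

\subsection{An admissible ring with trivial units}

Let $\pi$, $\rho$ and $t$ be as in Proposition \ref{group}. The map $\chi$ extends to
a surjection of rings $\Z[\cZ]\rightarrow A$. Let $J\subset\Z[\pi]$ be the ideal
generated by its kernel, and put
\begin{equation*}
R=\Z[\pi]/J=A\otimes_{\Z[\cZ]}\Z[\pi].
\end{equation*}
The ring $A$ is central in $R$. If we choose a lift $\hat g\in\pi$ of each
$g\in\pi/\cZ$, then the elements $\hat g$ form an $A$-basis of $R$. The
representation $\rho$ extends to an $A$-algebra homomorphism
$\rho:R\rightarrow M_m(B)$.

\begin{lemma}
\label{ring}The ring $R$ is admissible. Every unit of $R$ has the form $a\hat g$
with $a\in A^{\times}$ and $g\in\pi/\cZ$.
\end{lemma}

\begin{proof}
Inversion on $\mu$ extends to an involution of $A$, so $J$ is invariant under the
involution of $\Z[\pi]$. Choose $h\in\cZ$ with $\chi(h)=\zeta$. The element
$h^{2}-h+1$ lies in $J$ and has augmentation $1$. Hence $I+J=\Z[\pi]$. The ring $R$
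has invariant basis number because it maps to $M_m(B)$. The central element $h$
acts as the identity on $H_{\ast}(\pi;R)$, and it also acts as multiplication by
$\zeta$. Since $1-\zeta$ is a unit, $H_{\ast}(\pi;R)=0$. So $R$ is admissible.

For the units we use the standard argument for ordered groups. Let
$v=\sum v_g\hat g$ be a unit, and let $\mathfrak{p}$ be a prime ideal of $A$. Let
$X,Y\subset\pi/\cZ$ be the supports of $v^{-1}$ and of $v$ modulo $\mathfrak{p}$.
Fix a left order on $\pi/\cZ$. The largest element of $XY$ can be written in only
one way as $xy$ with $x\in X$ and $y\in Y$, because $y$ must be the largest element
of $Y$. The same holds for the smallest element. If $Y$ had more than one element,
these two elements of $XY$ would be distinct. As $A/\mathfrak{p}$ is a domain, both
would lie in the support of $v^{-1}v=1$, which is impossible.

Thus, for each prime $\mathfrak{p}$, exactly one coefficient $v_g$ lies outside
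$\mathfrak{p}$. In other words, the open sets $\{\mathfrak{p}:v_g\notin\mathfrak{p}\}$
partition $\mathrm{Spec}\,A$. An idempotent of $\mathbb{C}[C]$ of rank $j$ has
identity coefficient $j/125$. Therefore $A$ has no idempotents other than $0$ and
$1$, and $\mathrm{Spec}\,A$ is connected. It follows that one coefficient of $v$ is
a unit and that all the others are nilpotent. The latter are zero, since
$A\subset\mathbb{C}[C]$ is reduced.
\end{proof}

By Lemma \ref{ring}, $\rho$ takes each unit of $R$ to a monomial matrix whose nonzero
entries have the form $as^{j}$ with $a\in A^{\times}$. The class of such a matrix
in $K_1(B)$ is killed by $\nu$. We obtain a homomorphism
\begin{equation*}
\delta=\nu\circ\rho_{\ast}:\hK(R)\rightarrow NK_1(A).
\end{equation*}

\subsection{Contractible manifolds with the same interior}

Fix $d\geq6$ and put $n=d-1$. As in Nagy, Nicholson and Powell \cite{nnp}, we take
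the torsions of the $h$-cobordisms from a Nil group.

By Lemma \ref{nil}, there is an element $x\in NK_1(\Z[C])$ of order $5$. The
sequence $x,F_2x,F_2^{2}x,\ldots$ is eventually zero. Replacing $x$ by its last
nonzero term, we may assume that $F_2x=0$. Write $x=[1-uQ]$ with $Q$ nilpotent, and
put $\bar x=[1-uQ^{\ast}]$. Then $5\bar x=0$ and $F_2\bar x=0$. The ring $A$ is free
of rank two over $\Z[C]$, so extension of scalars followed by transfer is
multiplication by $2$. Hence the image of $x$ in $NK_1(A)$ still has order $5$. We
keep the names $x$ and $\bar x$ for the images in $NK_1(A)$.

Regard $Q$ as a matrix over the central subring $A$ of $R$. For $g\in\pi$ define
\begin{equation*}
y(g)=[1-gQ]-(-1)^{n}[1-g^{-1}Q^{\ast}]\in\hK(R),\qquad w(g)=\delta(y(g)).
\end{equation*}
The two terms of $y(g)$ are the images of $x$ and $\bar x$ under ring homomorphisms
$A[u]\rightarrow R$. Therefore $5w(g)=0$. Let $\mathcal{K}$ be the set of positive
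integers $k$ with $k\equiv1\pmod{750\cdot m!}$. By (\ref{FV}),
\begin{equation}
F_kV_kw(g)=w(g)\qquad\text{for all }k\in\mathcal{K},\ g\in\pi .  \label{ret}
\end{equation}

\begin{lemma}
\label{power}We have $w(t)\neq0$. Moreover, $w(g^{k})=V_kw(g)$ for all $g\in\pi$ and
$k\in\mathcal{K}$.
\end{lemma}

\begin{proof}
For $P=\rho(g)$, we have
\begin{equation}
w(g)=\nu\big([1-Q\otimes P]-(-1)^{n}[1-Q^{\ast}\otimes P^{-1}]\big).  \label{w}
\end{equation}
When $g=t$, the matrix $P$ is diagonal. Only the diagonal entries of $P$ and $P^{-1}$
which are positive powers of $s$ contribute to (\ref{w}). By Proposition
\ref{group}(iii),
\begin{equation*}
w(t)=V_2x-2(-1)^{n}\bar x .
\end{equation*}
Hence $F_2w(t)=2x\neq0$.

Now let $g$ be arbitrary and $k\in\mathcal{K}$. As $k\equiv1\pmod{m!}$, the monomial
matrices $P^{k}$ and $\sigma_k(P)$ have the same underlying permutation as $P$.
Consider a cycle of length $\ell$ of this permutation. The product of the entries
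of $P$ along the cycle is $cs^{j}$ for some $c\in\mu$ and $j\in\Z$, and $P^{\ell}$
acts on the corresponding block by this scalar. The product along the same cycle
is then $(cs^{j})^{k}$ for $P^{k}$, and it is $cs^{jk}$ for $\sigma_k(P)$. These are
equal, because $k\equiv1\pmod{750}$. Invertible monomial matrices with the same
permutation and the same cycle products are conjugate by a diagonal matrix. So
$P^{k}$ is conjugate to $\sigma_k(P)$ in $GL_m(B)$. The second assertion now follows
from (\ref{w}) and (\ref{sig}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{contr}]
By Proposition \ref{group}(ii), we may identify $C$ with a subgroup of $\cZ$. Then
$Q$ is a nilpotent matrix with central entries over $\Z[\pi]$. For
$k\in\mathcal{K}$, put
\begin{equation*}
\xi_k=[1-t^{k}Q]\in\Wh(\pi),\qquad\text{so that}\quad
\big(\xi_k-(-1)^{n}\bar\xi_k\big)_R=y(t^{k}).
\end{equation*}
By Lemma \ref{ring}, Theorem \ref{main} applies to $\pi$ and $R$. It gives compact
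contractible $d$-manifolds $M_{\xi_k}$ with diffeomorphic interiors. Write
$Y_k=\partial M_{\xi_k}$. We will show that each simple homotopy type occurs only
finitely often among the $Y_k$.

Suppose, on the contrary, that for infinitely many $k\in\mathcal{K}$ there is a
simple homotopy equivalence from $Y_k$ to one fixed member of the family. Let
$\alpha_k$ be the automorphism of $\pi$ that it induces. Every $\alpha_k$ preserves
the center $\cZ$, and the set $\mathrm{Hom}(\cZ,\mu)$ is finite. So there is an
infinite set $\mathcal{K}'\subset\mathcal{K}$ on which
$\chi\circ\alpha_k^{-1}|_{\cZ}$ is constant.

Fix $l\in\mathcal{K}'$. For each $k\in\mathcal{K}'$, there is a simple homotopy
equivalence $Y_k\rightarrow Y_l$ which induces $\beta_k=\alpha_l^{-1}\alpha_k$. We
have $\chi\circ\beta_k=\chi$ on $\cZ$. Hence $\beta_k(J)=J$, and the induced
automorphism of $R$ fixes $A$ pointwise. Put $g_k=\beta_k(t)$. Theorem
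\ref{main}(iii) gives $y(g_k^{k})=y(t^{l})$. Applying $\delta$ and Lemma
\ref{power}, we get
\begin{equation}
V_kw(g_k)=V_lw(t).  \label{eq}
\end{equation}
The right side does not depend on $k$. By (\ref{FV}), we can choose
$k\in\mathcal{K}'$ so large that $F_k$ kills it. Then (\ref{ret}) gives $w(g_k)=0$,
and (\ref{eq}) becomes $V_lw(t)=0$. Using (\ref{ret}) once more, we get $w(t)=0$.
This contradicts Lemma \ref{power}.

We can therefore choose an infinite sequence $M_1,M_2,\ldots$ among the $M_{\xi_k}$
whose boundaries are pairwise not simple homotopy equivalent. By Chapman's theorem
\cite{cha}, these boundaries are pairwise non-homeomorphic. Hence so are the $M_i$.
\end{proof}

\subsection{Homology spheres with homeomorphic suspensions}

The last step repeats the passage from $h$-cobordisms to polyhedra in Milnor
\cite{mi61}.

\begin{proof}[Proof of Corollary \ref{susp}]
Take $d=n+1$ in Theorem \ref{contr}, and let $\Sigma_i=\partial M_i$. These homology
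spheres are pairwise non-homeomorphic. Each is joined by an $h$-cobordism to the
homology sphere $\Sigma$ from the proof of Theorem \ref{main}. By Lemma \ref{hcob},
the interior of this $h$-cobordism is diffeomorphic both to
$\Sigma\times\mathbb{R}$ and to $\Sigma_i\times\mathbb{R}$. This proves (i).

The suspension of $\Sigma_i$ is the end compactification of
$\Sigma_i\times\mathbb{R}$, so the suspensions are all homeomorphic. The two
suspension points are the only points whose links are not PL spheres. A PL
homeomorphism between two of the suspensions would preserve these points. Their
links $\Sigma_i$ and $\Sigma_j$ would then be PL homeomorphic, which forces $i=j$.
\end{proof}

\end{document}
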